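\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Iw}{Iw}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
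\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Oddness of regular polarized representations]{Oddness of regular polarized Galois representations and critical Asai Selmer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a polarized $p$-adic Galois representation of a CM field, of any dimension, has Bella\"iche--Chenevier sign $+1$ if it has distinct Hodge--Tate weights, is potentially diagonalizable at $p>2$ and stays irreducible over the cyclotomic tower. We assume neither automorphy nor any property of the residual representation. Berger showed that certain residually reducible polarized representations yield an element in the Selmer group of one of two Asai representations, selected by this sign. In regular weight we deduce that it is always the one with the parity required for criticality, and we remove the Vandiver-type hypothesis from his oddness criterion.
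\end{abstract}

\maketitle

\section{Introduction}

Ribet's converse to Herbrand's theorem \cite{Rib} starts from a cusp form of weight $k$ congruent to an Eisenstein series and ends with a class in the Selmer group of $\Q(1-k)$. This motive is critical because $k$ is even, that is, because the Galois representation of the cusp form is odd. An even representation with a similar reduction would contribute to the plus part of the class group of $\Q(\mu_p)$, whose order is prime to $p$ according to Vandiver's conjecture.

Berger found the same mechanism for the Asai representations $\As^{\pm}(\rho)$, the two natural extensions of $\rho\otimes\rho^c$ from a CM field $K$ to its totally real subfield $K^+$. We recall his main result. Signs are defined in Section \ref{s:signs}, and $H^1_{\Sigma^+}$ is the Bloch--Kato Selmer group with no condition at $\Sigma^+$.

\begin{thm}[\cite{Ber} Theorem 7.1]\label{berger}
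Let $p>2$, let $E/\Q_p$ be finite with ring of integers $\Oo$, and let $\Psi:G_{K^+}\to E^*$ be a character. Let $\rho:G_K\to\GL_n(E)$ be residually irreducible with $\ov\rho\not\cong\ov\rho^{c\vee}\ov\Psi^{-1}$. Let $R:G_K\to\GL_{2n}(E)$ be absolutely irreducible, unramified outside a finite set $\Sigma$ and short crystalline above $p$, with
$$R^\vee\cong R^c\otimes\Psi|_{G_K},\qquad \ov R^{\rm ss}\cong\ov\rho\oplus\ov\rho^{c\vee}\ov\Psi^{-1}.$$
Then, for $\tilde c$ a complex conjugation and $\Sigma^+$ the set of places below $\Sigma$,
$$p\mid\#H^1_{\Sigma^+}\big(K^+,\As^{-\Psi(\tilde c)\sign(R,\Psi,\tilde c)}(\rho)\otimes\Psi\otimes E/\Oo\big).$$
\end{thm}

The parity required for criticality is $-\Psi(\tilde c)$ (\cite{Ber} Proposition 6.3). So one needs the sign of $R$ to be $+1$, as the Fontaine--Mazur and Langlands conjectures predict when $R$ has distinct Hodge--Tate weights.

For regular algebraic automorphic $R$ this is due to Bella\"iche and Chenevier \cite{BC}. Calegari \cite{Cal} proved it for two-dimensional representations with sufficiently large residual image. For ordinary representations with large residual image it follows from Qian's potential automorphy theorem \cite{Qia}. These residual hypotheses exclude the representations in Theorem \ref{berger}, while modularity theorems for residually reducible representations, such as \cite{Pan,DT}, assume oddness. Berger obtained oddness of $R$ by assuming that a non-critical Selmer group vanishes, an analogue of Vandiver's conjecture (\cite{Ber} Corollary 8.3).

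We determine the sign without any of these assumptions.

\begin{thm}\label{odd}
Let $p>2$, let $K$ be a CM field, and let $R:G_K\to\GL_d(\ov\Q_p)$ be continuous and unramified almost everywhere, with $R^\vee\cong R^c\otimes\Psi|_{G_K}$ for a character $\Psi$ of $G_{K^+}$. Assume that
\begin{enumerate}
\item at all $v\mid p$, $R$ is potentially diagonalizable with distinct Hodge--Tate weights for each embedding;
\item $R|_{G_{K(\mu_{p^\infty})}}$ is irreducible.
\end{enumerate}
Then $\sign(R,\Psi,c_v)=+1$ for every infinite place $v$ of $K^+$.
\end{thm}

Condition (2) concerns $R$ and not its reduction. Both (2) and potential diagonalizability are automatic for irreducible short crystalline representations, and we obtain the following sharpening of Theorem \ref{berger}.

\begin{thm}\label{selmer}
In Theorem \ref{berger} suppose that $R$ has distinct Hodge--Tate weights for each embedding. Then $(R,\Psi)$ is totally odd and
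$$p\mid\#H^1_{\Sigma^+}\big(K^+,\As^{-\Psi(\tilde c)}(\rho)\otimes\Psi\otimes E/\Oo\big).$$
\end{thm}

Both conclusions can fail if weights repeat (Example \ref{ex}). Remark \ref{left} lists the cases of the general prediction that we do not reach.

As in \cite{Cal}, oddness comes from potential automorphy. We show that $r_0=R\otimes W$ is potentially automorphic for a suitable odd $W$. Since the sign of $r_0$ is unknown, unitary groups are not available, and we patch the cohomology of $\GL_n$ over a CM field following Calegari and Geraghty \cite{CG}. There are three steps.

In Section \ref{s:aux} a variant of Harris's tensor product trick \cite{Har} produces $W$ and a potentially automorphic $r_1$ with the same reduction and local behaviour as $r_0$.

In Section \ref{s:path} we join $r_0$ to $r_1$, modulo arbitrarily high powers of $p$, by a family over an integral domain. The family ramifies at auxiliary primes, where tame inertia acts by a polynomial in Frobenius. The idea that a deep enough congruence can replace a large residual image comes from Thorne's work on $\GL_2$ \cite{Tho}; see also \cite{FKP,DT}.

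In Sections \ref{s:local} and \ref{s:patch} we realise this local condition on the automorphic side by deforming the compact induction from a hyperspecial subgroup. With the usual Taylor--Wiles levels one loses control of ranks when the residual image is small (see \cite{Pan,NT,AHTWb}). Our complexes have constant ranks. The patched cohomology is therefore finitely generated, its support is closed, and automorphy spreads along the family.

An essential input is the local-global compatibility for torsion classes in the recent preprints of A'Campo, Hevesi, Thorne and Whitmore \cite{AHTWa,AHTWb} and Hevesi \cite{Hev}. We state what we use as Theorem \ref{lgc}.

\section{Notation}

We fix $p>2$ and an isomorphism $\ov\Q_p\cong\mathbf C$. The coefficient field $E/\Q_p$ is finite and is enlarged when necessary. It has ring of integers $\Oo$, uniformizer $\varpi$ and residue field $\F$. CM fields are totally imaginary. For a number field $F$ put $F_\infty=F(\mu_{p^\infty})$, and let $\epsilon$ be the cyclotomic character. The residue field at a finite place $v$ has $q_v$ elements.

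Representations are continuous, and those of $G_F$ are unramified almost everywhere. Irreducible means absolutely irreducible, and \emph{regular} means that the Hodge--Tate weights are distinct for each embedding. \emph{Short crystalline} means that $p$ is unramified in the base field and that the representation is crystalline with weights in an interval of length $p-2$. A representation is \emph{automorphic} if it is attached by \cite{HLTT,Sch} to a regular algebraic cuspidal representation of $\GL_n(\mathbf A_F)$, self-dual or not. We use the geometric normalisations of \cite{AHTWb}.

Two crystalline representations \emph{connect} if they lie on a common irreducible component of a crystalline lifting ring. A representation is \emph{potentially diagonalizable} if it connects to a sum of crystalline characters over a finite extension. By \cite{BLGGT} \S1.4, connecting over a finite extension is an equivalence relation. It is independent of lattices, compatible with sums, tensor products and duals, and unaffected by unramified twists of summands. Short crystalline representations are potentially diagonalizable (\cite{BLGGT} Lemma 1.4.3), and an ordinary crystalline representation potentially connects to its semisimplification.

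A representation of a $p$-adic local Galois group over a profinite ring has \emph{type} $[a,b]$ if its finite quotients are subquotients of lattices in semistable representations with weights in $[a,b]$.

A finite CM extension $F'/F$ is \emph{harmless} if it preserves the joint image of $\epsilon$ and the finitely many representations under discussion. This image will always be a compact $p$-adic analytic group, so its Frattini subgroup is open. Hence it suffices that $F'$ be linearly disjoint from one fixed finite extension. By \cite{CHT} Lemma 4.1.2 there are solvable harmless extensions whose completions above finitely many places contain prescribed local fields. We usually write $F$ again for $F'$.

\section{Polarized Galois representations and signs}\label{s:signs}

Let $F$ be a CM field. A pair $(R,\Psi)$ is \emph{polarized} if $R$ is an irreducible representation of $G_F$, $\Psi$ is a character of $G_{F^+}$, and $R^\vee\cong R^c\otimes\Psi|_{G_F}$. For each complex conjugation $c_v$ there is then a non-zero bilinear form, unique up to scalars, with
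$$\langle R(g)x,R(c_vgc_v)y\rangle=\Psi(g)^{-1}\langle x,y\rangle\qquad(g\in G_F).$$
We put $\sign(R,\Psi,c_v)=+1$ if it is symmetric and $-1$ if it is alternating. The pair is \emph{totally odd} if all these signs are $+1$. As long as the representations stay irreducible, signs multiply in tensor products and are unchanged by restriction to CM extensions.

\begin{thm}[\cite{BC}, \cite{Pat}]\label{bc}
If $(R,\Psi)$ is polarized and $R$ is automorphic, then $(R,\Psi)$ is totally odd.
\end{thm}

Indeed, by strong multiplicity one the cuspidal representation satisfies $\pi^\vee\cong\pi^c\otimes(\chi\circ{\rm Nm}_{F/F^+})$ for a Hecke character $\chi$. Patrikis shows that $\chi_v(-1)$ is then independent of $v\mid\infty$, and under this condition the assertion is the theorem of Bella\"iche and Chenevier (see \cite{BLGGT} Theorem 2.1.1). Such an $R$ is moreover pure at every finite place \cite{Car}.

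\begin{thm}[\cite{PT} Theorem 2.1]\label{pt}
A regular, pure, totally odd polarized weakly compatible system over a CM field becomes a direct sum of polarized automorphic systems over a finite CM extension. This extension can be chosen linearly disjoint from any given finite extension.
\end{thm}

\section{Auxiliary representations}\label{s:aux}

\begin{definition}
Let $k/\Q_l$ be finite. Two representations of $G_k$ are \emph{linked} if, after finite extensions of $k$ and $E$, they are isomorphic to the fibres at two $E$-points of a representation $G_k\to\GL_n(\Oo(Y))$, with $Y$ a connected normal affinoid. If $l=p$ we require all fibres to be semistable with weights in a fixed interval.
\end{definition}

This property survives tensoring with a fixed representation (de Rham if $l=p$).

\begin{lemma}\label{link}
If $l\ne p$, representations with conjugate monodromy operators are linked. If $l=p$, representations that potentially connect are linked.
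\end{lemma}

\begin{proof}
Let $l\neq p$. After conjugating and extending $k$, the two representations agree on inertia, which acts unipotently, and both are trivial modulo $p$. If $\Phi_0,\Phi_1$ are the images of a Frobenius element, send it to $\Phi_0+T(\Phi_1-\Phi_0)$ over the closed unit disc. This respects the tame relation, which is linear in the image of Frobenius.

For $l=p$, normalise the common component. Its rigid generic fibre is normal and connected (\cite{dJ} Lemma 7.3.5). It is an increasing union of affinoids, and a connected component of one of them contains points above both representations.
\end{proof}

\begin{prop}\label{companion}
Let $(R,\Psi)$ be as in Theorem \ref{odd}, with $d\ge2$. There are a harmless extension $F/K$, a totally odd polarized representation $W$ of $G_F$, and a representation $r_1$ of $G_F$ such that, with $r_0=R|_{G_F}\otimes W$:
\begin{enumerate}[(i)]
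\item $r_0$ and $r_1$ are irreducible on $G_{F_\infty}$, and the elements with distinct eigenvalues are dense in $r_1(G_{F_\infty})$;
\item $\ov r_0^{\rm ss}\cong\ov r_1^{\rm ss}$;
\item $r_0$ and $r_1$ are linked at every finite place;
\item $r_1$ belongs to a regular, pure, totally odd polarized weakly compatible system.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a character.} After a harmless extension, the places above $p$ and the ramified places of $R$ are split over $F^+$, and for $v\mid p$ the restriction of $R$ connects to a sum $\chi_{v,1}\oplus\dots\oplus\chi_{v,d}$. The character $\Psi$ is de Rham, so it equals some $\epsilon^w$ up to finite order. By the polarization we may arrange that $\chi_{v,i}\chi_{v^c,i}^c$ has the weights of $\epsilon^{-w}$.

Choose a totally real cyclic extension $L^+/F^+$ of degree $d$ in which all these places split completely, with $L=FL^+$ linearly disjoint from $F_\infty$ over $F$. Number the places of $L^+$ above each of them. By \cite{BLGGT} Lemma A.2.5 there is an algebraic character $\theta$ of $G_L$ with $\theta\theta^c=\epsilon^{-w}$ that has the weights of $\chi_{v,i}$ at the $i$-th place above each $v\mid p$.

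\emph{Step 2: two-dimensional representations.} Let $v\nmid p$ be a ramified place of $R$, and let $n_1,\dots,n_t$ be the sizes of the Jordan blocks of its monodromy operator. They are the same at $v^c$. Label the $d$ places of $L^+$ above $v|_{F^+}$ by assigning the label $n_i$ to $n_i$ of them, for each $i$. Fix one more place $u_0$ of $F^+$ that splits completely in $L^+$. For $2\le j\le d$ choose an elliptic curve $\mathcal E'_j/L^+$ which
\begin{itemize}
\item has good ordinary reduction above $p$;
\item is potentially multiplicative exactly at the places labelled $j$;
\item is potentially supersingular at exactly one place above $u_0$.
\end{itemize}
Strong approximation and quadratic twisting give such curves with infinitely many $j$-invariants. Over a given totally real field all but finitely many $j$-invariants are modular (\cite{FLS} Theorem 5), so we may take $\mathcal E_j'$ modular. By the last condition its $d$ conjugates are pairwise geometrically non-isogenous; in particular they do not have complex multiplication. Choose also a non-CM curve $\mathcal E/\Q$ with integral $j$-invariant and good ordinary reduction at $p$.

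Move in the Hida families \cite{Wil} through $\mathcal E$ and $\mathcal E_j'$. For every large $k_j$ of the form $1+(p-1)p^e$ we get modular representations $\beta_j$ of $G_\Q$ and $\beta'_j$ of $G_{L^+}$ with determinant $\epsilon^{-k_j}$, ordinary and crystalline above $p$ with weights $\{0,k_j\}$. They tend to the representations of the curves as $e\to\infty$. We take them close enough for the following two properties.

First, away from $p$ they have non-zero monodromy exactly where the curves do. Indeed, the tame level is fixed, non-zero monodromy is an open condition, and it forces a ratio $q_v$ of Frobenius eigenvalues that would persist in the limit.

Second, on every open subgroup $\ad^0\beta_j$ is irreducible, and the $d$ conjugates of $\ad^0\beta_j'$ are irreducible and pairwise non-isomorphic. For the curves this follows from the theorems of Serre and Faltings. It is an open condition, as it says that the logarithms of finitely many elements generate a product of full matrix algebras.

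Put
$$B=\bigotimes_{j=2}^d\Sym^{j-1}\beta_j,\quad B'=\bigotimes_{j=2}^d\Sym^{j-1}\beta'_j,\quad R'=R\otimes B,\quad R''=\Ind_{G_L}^{G_F}(\theta\otimes B').$$
We choose $k_2$ larger than all differences of weights of $R$, and $k_2\ll k_3\ll\dots\ll k_d$, so that $R'$ is regular.

\emph{Step 3: comparison of $R'$ and $R''$.} At $v\mid p$ both potentially connect to
$$\Big(\bigoplus_i\chi_{v,i}\Big)\otimes\bigotimes_j\Sym^{j-1}(1\oplus\epsilon^{-k_j}).$$
At a place labelled $j$, the monodromy of $B'$ has $d!/j$ blocks of size $j$. So at a ramified place $v\nmid p$ of $R$, both $R'$ and $R''$ have $d!$ blocks of size $n_i$ for each $i$. Elsewhere both are potentially unramified. By Lemma \ref{link} they are linked everywhere.

Consider the Lie algebra of the Zariski closure of the image of $R\oplus\bigoplus_j\beta_j$. The simple ideal that maps onto $\ad^0\beta_j$ is isomorphic to it as a representation of an open subgroup. It thus has the weight $k_j$, and maps to zero in $\ad R$ and in $\ad\beta_i$ for $i\ne j$. So the Zariski closure contains $1\times\SL_2^{d-1}$. In the same way, using Step 2, the closure for all the conjugates of all the $\beta'_j$ contains $(\SL_2^{d-1})^d$. Since $L_\infty/L$ is abelian, both statements hold for every open subgroup of $G_{L_\infty}$. Hence $R'$ is irreducible on $G_{F_\infty}$. So is $R''$, because its $d$ summands over $L_\infty$ are irreducible, distinct and permuted transitively.

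An element $g\in G_{F_\infty}$ permutes these summands in cycles of some length $e$. Select a summand in each cycle. As $s$ varies in $(\SL_2^{d-1})^d$, the element $(R''(g)s)^e$ acts on the selected summands by fixed scalars times arbitrary, independent elements of $\SL_2^{d-1}$. The torus weights of $\bigotimes_j\Sym^{j-1}$ are distinct, and non-zero because of the factor $j=2$. So $R''(g)s$ has distinct eigenvalues for some $s$. By Zariski density, every neighbourhood of $g$ in $G_{F_\infty}$ contains an element with distinct eigenvalues on $R''$.

\emph{Step 4: equalising the reductions.} Let $F_1/F^+$ be a finite Galois extension containing $F(\mu_p)$ over which $\ov R{}'$ and $\ov R{}''$ become trivial. Let $V=\F_p[\Gal(F_1/F^+)]$ and $m=2\dim V$. Then $\ov D=V\oplus V^\vee\ov\epsilon^{1-m}$ is symplectic with multiplier $\ov\epsilon^{1-m}$. It is free over $\F_p[\Gal(F_1/F)]$, and $\dim R'=\dim R''$, so
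\begin{equation}\label{absorb}
\ov R{}'\otimes\ov D\cong\ov R{}''\otimes\ov D.
\end{equation}

By \cite{BLGGT} Theorem 3.1.2, any symplectic representation with this multiplier, whatever its image, is the reduction of an ordinary polarized automorphic representation of weight $0$ over a totally real extension. The extension can be taken linearly disjoint from any given field. The lift is a fibre of the Dwork family, at a point $t$ chosen by Moret-Bailly's theorem with $v(t)<0$ for $v\mid p$; this condition makes it Steinberg at $v$. We impose the same open condition above one large prime $u_1$ at which $R'$ and $R''$ are unramified. The lift is then Steinberg above $u_1$ as well.

After a solvable harmless base change it descends to a definite unitary group. The ordinary Hecke algebra of that group is finite and torsion-free over weight space, and its points of dominant weight are classical (\cite{Ger} \S2). So the lift is a limit of classical points of the same tame level whose consecutive weights are arbitrarily far apart. Let $D$ be the representation at such a point. We choose it so that $R''\otimes D$ is regular, $D$ has the same semisimplified reduction as $\ov D$, and inertia above $u_1$ still acts through a regular unipotent element. Being semisimple, $D$ is then irreducible, and it is polarized and automorphic.

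Let $\mathbf S\subset\GL_m$ be generated by the $D(G_F)$-conjugates of the Zariski closure of this inertia group. It is a connected semisimple group. By Jacobson--Morozov it receives an $\SL_2$ that acts irreducibly, and this $\SL_2$ is principal in $\mathbf S$. Principal $\SL_2$'s are conjugate, so Schur's lemma gives $D(G_F)\subset\mathbf G_m\cdot\mathbf S$. As $R'$ and $R''$ are unramified above $u_1$, the Zariski closure of any open subgroup of $G_{F_\infty}$ under $R'\oplus R''\oplus D$ contains $1\times1\times\mathbf S$.

\emph{Step 5.} Put $W=B\otimes D$ and $r_1=R''\otimes D$. Irreducibility in (i) follows from Step 3 and the last sentence. If $R''(g)$ has distinct eigenvalues, so has $R''(g)\otimes D(g)s$ for general $s\in\mathbf S$, which gives the density statement. Property (ii) is \eqref{absorb}, and (iii) follows from Step 3. Finally, $\theta$, $\beta_j$, $\beta_j'$ and $D$ lie in pure, totally odd polarized compatible systems whose multipliers come from $F^+$. These properties pass to tensor products, symmetric powers and induction from $L$. This proves (iv) and the oddness of $W$.
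\end{proof}

\section{Joining two Galois representations}\label{s:path}

In Sections \ref{s:path}--\ref{s:patch} we consider any pair $r_0,r_1$ of dimension $n\geq 2$ satisfying (i)--(iv). After enlarging $E$ we can choose lattices with semisimple reduction. After a further ramified extension we may therefore assume that $r_0,r_1$ take values in $\GL_n(\Oo)$ and agree modulo $\eta^2$, where $0\neq\eta\in\varpi\Oo$.

\begin{lemma}\label{base}
There are integers $a\le b$, a complete Noetherian local $\Oo$-algebra $A$ with residue field $\F$, maps $x_0,x_1:A\to\Oo$, and $t\in\eta A$ with $x_0(t)=0$ and $x_1(t)=\eta^2$, with the following properties.
\begin{enumerate}
\item $A$ is a domain, and remains one when $E$ is enlarged.
\item Every decomposition group in $G_F$ at a finite place has an open subgroup $H$ with a representation $\tilde r_H:H\to\GL_n(A)$ such that $x_j\tilde r_H=r_j|_H$. It has finite image modulo each power of $p$, and has type $[a,b]$ if the place divides $p$.
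\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ run through the places that divide $p$ or ramify in $r_0\oplus r_1$. Let $Y$ be the product of affinoids $Y_v$ linking $r_0$ and $r_1$ and of the disc $|T|\le|\eta|$. It is connected and normal and has rational points, so it is geometrically integral. Let $x_0,x_1\in Y(E)$ be given by the marked points of the $Y_v$ and by $T=0$ and $T=\eta$ respectively.

After enlarging $E$, the fibre at $x_j$ of the family at $v$ is conjugate to $r_j$ under $\SL_n(E)$. Evaluation $\SL_n(E[T])\to\SL_n(E)^2$ is onto, by elementary matrices. We can therefore conjugate the family so that its two fibres equal $r_0$ and $r_1$. Restrict it to an open subgroup $H$ on which it is trivial modulo $p^2$, and call the result $\tilde r_H$.

Each $H$ is topologically finitely generated. Let $A\subset\Oo(Y)$ be the image of a power series ring over $\Oo$ whose variables map to $T$ and to the entries of $(\tilde r_H(h)-1)/p$, for the finitely many generators $h$. Put $t=\eta T$. Then $\tilde r_H$ takes values in $1+pM_n(A)$. Modulo $p^k$ this group is nilpotent of finite exponent, so the image of $H$ is finite. By compactness, a finite quotient of $A$ is a subquotient of the product of the rings of integers at finitely many points of $Y$. This gives the type at $p$.

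The subring $A_0=\Oo[[t]]$ surjects onto the pairs in $\Oo^2$ that are congruent modulo $\eta^2$. So every $(r_0(g),r_1(g))$ lifts to $\GL_n(A_0)$. Conjugation by such lifts handles the other decomposition groups above $v$. At the remaining places we lift the image of Frobenius.
\end{proof}

Put $I=\ker x_0\cap\ker x_1$. Since $A/I$ is torsion-free, $I\cap p^kA=p^kI$. We first construct an approximate global family whose precision exceeds the constants attached to its image.

\begin{prop}\label{approx}
After a finite CM extension of $F$ preserving the image of $(r_0,r_1,\epsilon)$, there are an integer $\kappa\ge {\rm ord}_p(n!)$ and, with $M=4\kappa+1$, a representation $\tilde r:G_F\to\GL_n(A/p^MI)$ such that:
\begin{enumerate}[(a)]
\item $x_j\tilde r=r_j$, and $\tilde r$ has finite image modulo $p^M$;
\item the $A$-span of $\tilde r(G_{F_\infty})$ contains $p^\kappa M_n(A/p^MI)$;
\item for some $\gamma_0\in G_F$, $\tilde r(\gamma_0)$ is scalar and $\epsilon(\gamma_0)-1$ divides $p^\kappa$;
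\item for each finite $v$, $\tilde r|_{G_{F_v}}$ lifts to some $\tilde r_v:G_{F_v}\to\GL_n(A)$, of type $[a,b]$ if $v\mid p$.
\end{enumerate}
These properties persist under harmless extensions of $F$ and enlargements of $E$.
\end{prop}

\begin{proof}
Let $\cH$ be the image of $(r_0,r_1,\epsilon)$ and $\cG$ its preimage in $\GL_n(A_0)\times\Z_p^*$. Consider the $A_0$-span of the matrices $g$ with $(g,1)\in\cG$. It contains $t(t-\eta^2)M_n(A_0)$. By (i) and Burnside's theorem it generates $M_n(E)^2$ modulo this ideal after inverting $p$. So it contains $p^\kappa M_n(A_0)$ for some $\kappa$.

The character $\epsilon$ does not factor through the image of $G_F$ in ${\rm PGL}_n(E)^2$. Otherwise it would define a non-zero invariant linear form on the Lie algebra of that image. But this Lie algebra lies in $\ad^0r_0\oplus\ad^0r_1$, which is semisimple and has no invariants. Hence $\cG$ contains a pair $(z,u)$ with $z$ scalar and $u\ne1$. Increase $\kappa$ until $u-1$ and $n!$ divide $p^\kappa$ in $\Z_p$.

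Let $\cG_M$ be the image of $\cG$ in $\GL_n(A/p^MI)\times\Z_p^*$. As $t\in\eta A$, the image of $A_0$ in $A/p^M$ is finite, so $\cG_M\to\cH$ has finite kernel. For (a)--(c) it suffices to lift $G_{F'}\to\cH$ to a surjection onto $\cG_M$, for some CM extension $F'$. Divide by an open normal subgroup of $\cG_M$ that meets the kernel trivially and lies in the Frattini subgroup. We are reduced to the same problem for a surjection of finite groups $G\to\ov G$ and a surjection $\varphi:G_F\to\ov G$.

We argue as in \cite{Cal} Proposition 3.2. Let $Z$ be the open subset of the regular representation of $G$ on which $G$ acts freely. Let $Z_\varphi$ be the twist by $\varphi$ of $Z/\ker(G\to\ov G)$, a smooth geometrically connected variety over $F$. Pulling back the torsor $Z\to Z/G$ to a point of $Z_\varphi$ over a field $k$ gives a lift $G_k\to G$ of $\varphi|_{G_k}$. Every lift arises in this way, because twists of $Z$ are open in affine space by Hilbert 90.

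For each $g\in G$ choose a different place of $F^+$, split as $vv^c$ in $F$ and unramified for $\varphi$, such that $\varphi({\rm Frob}_v)$ is conjugate to the image of $g$. The points of $Z_\varphi(F_v)$ giving an unramified lift with Frobenius conjugate to $g$ form a non-empty open set, and $Z_\varphi(F_{v^c})\neq\emptyset$. The Weil restriction of $Z_\varphi$ to $F^+$ also has points at all real places. Moret-Bailly's theorem \cite{MB} gives a point over a totally real extension in which the chosen places split completely, lying in the prescribed open sets. The image of the resulting lift meets every conjugacy class of $G$, so it is $G$.

Finally, consider one of the finitely many places that divide $p$ or ramify in $\tilde r$. The representations $\tilde r$ and $\tilde r_H$ agree modulo $I$, and on a small open subgroup both are trivial modulo $p^M$. There they agree modulo $p^MI$. So (d) holds at these places after a harmless extension. At the other places we lift Frobenius.
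\end{proof}

Let $S$ be a finite set of finite places containing those above $p$ and those where $\tilde r$ ramifies. Consider the field cut out by $(\tilde r,\epsilon)$ modulo $p^M$, and let $F_2$ be its maximal abelian extension of exponent $p^M$ unramified outside $S$. This is a finite Galois extension of $F$. Choose finitely many $\sigma_i\in G_{F_\infty}$ representing every element of the image of $G_{F_\infty}$ in $\Gal(F_2/F)$. By (i) we may assume that each $r_1(\sigma_i)$ has distinct eigenvalues.

\begin{prop}\label{newton}
Let $N\ge M$. Let $Q''=\{v_i\}$ consist of distinct places outside $S$ with $q_{v_i}\equiv1\bmod p^{2N}$, with Frobenius lifts $\phi_i$ that agree with $\sigma_i$ on $F_2$. Let $\tau_i$ generate tame inertia at $v_i$. Then there is a representation
$$\tilde r_N:G_{F,S\cup Q''}\to\GL_n(A/p^NI),$$
congruent to $\tilde r$ modulo $p^{2\kappa+1}I$, which is conjugate to the reduction of $\tilde r_v$ at each $v\in S$, is tame at each $v_i$, and satisfies
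\begin{equation}\label{tame}
\tilde r_N(\tau_i)=1+b_i\,\tilde r_N(\phi_i)\qquad\text{for some }b_i\in p^{2\kappa+1}I.
\end{equation}
\end{prop}

\begin{proof}
Put $C=2\kappa$, so that $M=2C+1$. Let $X=I/p^{C+1}I$, a profinite $A$-module with Pontryagin dual $X^\vee$. The group $G_F$ acts on $M_n(X)$ by conjugation through $\tilde r$.

Let $\mathcal L_i\subset H^1(F_{v_i},M_n(X))$ consist of the classes of the tame cocycles $w$ with $w(\phi_i)$ arbitrary and $w(\tau_i)\in X\cdot\tilde r(\phi_i)$. Write $H^*_c$ for the cohomology of the shifted cone of restriction to all places of $S\cup Q''$, and put
$${\rm Ob}={\rm coker}\Big(\bigoplus_i\mathcal L_i\to H^2_c(G_{F,S\cup Q''},M_n(X))\Big).$$

We claim that $p^C\,{\rm Ob}=0$. By Poitou--Tate duality, applied to the finite quotients of $X$, the dual of ${\rm Ob}$ is the subgroup of $H^1(G_{F,S\cup Q''},M_n(X^\vee)(1))$ orthogonal to all $\mathcal L_i$. A cocycle $z$ representing such a class is unramified at $Q''$ and satisfies $\tr(z(\phi_i)\tilde r(\phi_i))=0$. It factors through $\Gal(F_2/F)$, so
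$$\tr(z(\sigma)\tilde r(\sigma))=0\qquad\text{for all }\sigma\in G_{F_\infty}.$$
Apply this to $h\sigma$ and $\sigma$, with $h\in\ker(\tilde r,\epsilon)$. We get $\tr(z(h)\tilde r(\sigma))=0$, hence $p^\kappa z(h)=0$ by (b). Thus $z'=p^\kappa z$ factors through the image of $(\tilde r,\epsilon)$, in which $\gamma_0$ is central. The equation $z'(\gamma_0g)=z'(g\gamma_0)$ reads
$$(\epsilon(\gamma_0)-1)z'(g)=(g-1)z'(\gamma_0).$$
By (c), $p^{C}z$ is a coboundary. This proves the claim.

We now construct $\tilde r_k$ with the stated properties for $M\le k\le N$, starting with $\tilde r_M=\tilde r$ and $b_i=0$. Given $\tilde r_k$ with $k<N$, consider the square-zero extensions
$$A/p^{k+C+1}I\to A/p^kI\qquad\text{and}\qquad A/p^{k+1}I\to A/p^{k-C}I.$$
Both kernels are identified with $X$. The natural map from the first extension to the second induces multiplication by $p^C$ on $X$.

Lift the local restrictions of $\tilde r_k$ along the first extension. At $v\in S$ use a conjugate of $\tilde r_v$. At $v_i$ take any lift $\Phi$ of $\tilde r_k(\phi_i)$ and send $\tau_i$ to $1+b_i\Phi$; this commutes with $\Phi$ and has order dividing $p^{2N}$, so the tame relation holds. The obstruction to a global lift that is conjugate to these local lifts is a class in $H^2_c$.

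Now map all the data to the second extension. The obstruction is multiplied by $p^C$, so it dies in ${\rm Ob}$. It therefore vanishes after we twist the local lifts at the $v_i$ by cocycles defining $\mathcal L_i$. Since $b_iX=0$, such a twist preserves the shape \eqref{tame}, and it changes $b_i$ by an element of $p^{k-C}I$. We obtain $\tilde r_{k+1}$, congruent to $\tilde r_k$ modulo $p^{k-C}I$. As $k-C\ge C+1$, it has all the required properties.
\end{proof}

\section{Deforming the hyperspecial level}\label{s:local}

We construct the automorphic counterpart of \eqref{tame}. Let $v\nmid p$, let $G=\GL_n(F_v)$, and let $\Iw\subset G_0=\GL_n(\Oo_{F_v})$ be the Iwahori subgroup. Let $\Delta_v$ be the maximal $p$-quotient of the diagonal torus over the residue field, and $\Iw_1=\ker(\Iw\to\Delta_v)$.

There are commuting characters $t_{v,1},\dots,t_{v,n}$ of $F_v^*$ with values in the Hecke algebra of $\Iw_1$ over $\Oo$ (\cite{ACC} \S2.2). On dominant elements of the torus they give the double coset operators, up to powers of $q_v$. Fix a Frobenius lift $\phi_v$ and a generator $\tau_v$ of tame inertia. Let $\alpha_i$ and $\zeta_i$ be the values of $t_{v,i}$ on the elements of $F_v^*$ that correspond to $\phi_v$ and $\tau_v$ under class field theory. The $\zeta_i$ give the standard action of $\Delta_v$.

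Let $\Lambda'$ be a finite local $\Oo$-algebra, free over $\Oo/n!p^N$, and put $\Lambda=\Lambda'/p^N$. Let $s_0,\dots,s_{n-1}$ generate a proper ideal $\fs$, and put
$$f(X)=1+n!\,(s_0+s_1X+\dots+s_{n-1}X^{n-1}).$$

\begin{prop}\label{deform}
Suppose that $q_v\equiv1$ modulo a sufficiently large power of $p$, depending only on $\Lambda'$.
\begin{enumerate}
\item The operators $\zeta_if(\alpha_i)^{-1}$ define a twisted action of $\Delta_v$ on $\Lambda[G/\Iw_1]$, which makes it a free $\Lambda[\Delta_v]$-module. Let $\cV_f$ denote the coinvariants.
\item There is a $\Lambda[G]$-module $\Pi_f$, free over $\Lambda$, with $\Pi_f/\fs\cong(\Lambda/\fs)[G/G_0]$, and there are $G$-maps $\Pi_f\to\cV_f\to\Pi_f$ with composite $n!$.
\end{enumerate}
\end{prop}

\begin{proof}
We first work over $\Lambda'$. Choose $e$ with $f(X)^{p^e}=1$ in $\Lambda'[X]$, and assume that $n!\,p^{N+e}$ divides $q_v-1$ in $\Z_p$. Then the twisted action is defined. Modulo the maximal ideal of $\Lambda'$ it is the standard action, which is free. Lifting a basis proves (1), over $\Lambda'$ as well as over $\Lambda$. Write $\cV'_f$ for the coinvariants over $\Lambda'$, a free $\Lambda'$-module.

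Let $\Iw_{(e)}$ be the kernel of $\Iw\to\Delta_v/p^e$. Then $\cV_f'$ is the quotient of $\Lambda'[G/\Iw_{(e)}]$ by the images of the $\zeta_i-f(\alpha_i)$. The Hecke algebra of $\Iw_{(e)}$ has a basis $T_w$ indexed by $\widetilde W=(\Z\times\Z/p^e)^n\rtimes S_n$. We have $T_wT_{w'}=T_{ww'}$ when lengths add. For a simple affine reflection $s$ with coroot $\check\alpha$,
$$T_s^2=q_v+\sum_{u}T_{\check\alpha(u)s},$$
where $u$ runs over the units of the residue field (see \cite{Vig}; the element $-1$ is trivial in $\Delta_v$). Each term of the sum occurs $(q_v-1)/p^e$ times, so $T_s^2=1$ over $\Lambda'$. The Hecke algebra is therefore the group algebra $\Lambda'[\widetilde W]$, and $S_n$ permutes the pairs $(\alpha_i,\zeta_i)$. Hence $S_n$ acts on $\cV'_f$, commuting with $G$.

Modulo $n!\,\fs$, the module $\cV_f'$ is equivariantly identified with $\cV'_1=\Lambda'[G/\Iw]$. Lift this identification to a $\Lambda'$-linear map $\iota:\cV_1'\to\cV_f'$. Then
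$$\sum_{w\in S_n}w\iota w^{-1}=n!\,(\iota+\iota')$$
for a linear map $\iota'$ with values in $\fs\cV'_f$. The $n!$-torsion of $\cV_f'$ is $p^N\cV'_f$, so $\iota+\iota'$ is $S_n$-equivariant modulo $p^N$. It is the identity modulo $\fs$. Thus $\cV_f\cong\Lambda[G/\Iw]$ as $\Lambda[S_n]$-modules.

Let $\nu=\sum_{w\in S_n}w$ and $\Pi_f=\nu\cV_f$, which is $G$-stable. On $\Lambda[G/\Iw]$ the operator $\nu$ sums over the fibres of $G/\Iw\to G/G_0$. Its image is $\Lambda[G/G_0]$, a free direct summand over $\Lambda$. So $\Pi_f$ is a free direct summand of $\cV_f$ over $\Lambda$, and
$$\Pi_f/\fs=\nu(\cV_f/\fs)=(\Lambda/\fs)[G/G_0]$$
as $G$-modules. The two maps are the inclusion and $\nu$.
\end{proof}

\begin{rem}
The degeneration of the Iwahori--Hecke algebra at $q_v=1$ is used in \cite{CHT}. To first order in $\fs$, the deformation $\Pi_f$ is related to the degree one part of Venkatesh's derived Hecke algebra \cite{Ven}. The averaging argument is that of Maranda's theorem on lattices over group rings.
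\end{rem}

\section{Potential automorphy}\label{s:patch}

\begin{thm}\label{aut}
If $r_0,r_1$ satisfy (i)--(iv) of Proposition \ref{companion}, then $r_0$ becomes automorphic over a finite CM extension of $F$ over which it remains irreducible.
\end{thm}

\subsection{Set-up and quoted results}
Twist both representations by a power of $\epsilon$ so that the weights of purity of $r_1$ and $r_1^{c\vee}\epsilon^{1-2n}$ differ by more than $2$. Apply Proposition \ref{approx} and then Theorem \ref{pt}. After a harmless extension $r_1$ is attached to a polarized cuspidal $\pi$, of weight $\lambda$ say.

After a further solvable harmless extension (as in \cite{ACC} \S6.5) we can choose a finite set $S=S^c$, containing the places above $p$ and the ramified places of $\pi$ and $\tilde r$, with the following properties.
\begin{itemize}
\item $\pi$ has Iwahori-fixed vectors at every finite place.
\item Every rational prime that lies below $S$ or ramifies in $F$ splits in an imaginary quadratic subfield of $F$.
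\item For every $p$-adic place of $F^+$ there is a second one such that the local degrees of all the others add up to more than $[F^+:\Q]/2$.
\item $S$ contains a place $u\nmid2p$ at which $\pi$ is unramified and whose residue characteristic is unramified in $F$.
\end{itemize}
Let $U$ be the level that is hyperspecial outside $S$, Iwahori at $S-\{u\}$ and the principal congruence subgroup at $u$. Let $X_U$ be the locally symmetric space, $V_\lambda$ the integral coefficient system, and $l_0=n[F^+:\Q]-1$. Fix a prime $\ell$ that splits completely in $F$ and is prime to $S$. By purity and our twist, no two Frobenius eigenvalues of $r_1\oplus r_1^{c\vee}\epsilon^{1-2n}$ at a place above $\ell$ have ratio $\ell$. This is the setting of \cite{AHTWb} \S4. We assume that $E$ contains the eigenvalues of all elements of $r_1(G_F)$.

A \emph{Taylor--Wiles set} is a finite set $Q$ of places $v\nmid\ell$ outside $S$ such that $q_v\equiv1\bmod p$, $r_1({\rm Frob}_v)$ has distinct eigenvalues, and the residue characteristic of $v$ splits in an imaginary quadratic subfield of $F$. Let $U_1(Q)\subset U$ have level $\Iw_1$ at $Q$. Let $\T_Q$ be the abstract spherical Hecke algebra over $\Oo$ away from $S\cup Q$, and $\fm$ its maximal ideal attached to $\ov r_1$.

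Let $\cR_Q$ be the universal deformation ring of the determinant (pseudorepresentation) of $\ov r_1$ on $G_{F,S\cup Q}$. Let $\cR_Q^{[a,b]}$ be its quotient classifying determinants that come from a Cayley--Hamilton representation of type $[a,b]$ above $p$ (\cite{NT} \S2.3). The number of generators of $\cR_Q$ is bounded in terms of $\#Q$ (\cite{NT} Lemma 2.13). Characteristic polynomials of Frobenius elements define a map $\T_Q\to\cR_Q$ with dense image.

We use local-global compatibility in the following form. It is the input to the patching argument of \cite{AHTWb} \S4, and rests on \cite{AHTWa} at $p$ and on \cite{Hev} at $Q$. We have merged the nilpotent ideal and the bounded torsion that occur there into a single ideal $J$.

\begin{thm}[A'Campo--Hevesi--Thorne--Whitmore, Hevesi]\label{lgc}
There are integers $a\le b$ and $e\ge1$, and a spherical Hecke operator $\delta$ at $\ell$ with non-zero eigenvalue on $\pi$, such that the following holds for all Taylor--Wiles sets $Q$ and all $N$. Let $\T$ be the algebra of endomorphisms of $H^*(X_{U_1(Q)},V_\lambda/p^N)_\fm$ generated by $\T_Q$ and the values of the $t_{v,i}$, $v\in Q$. Then there are an ideal $J\subset\T$ with $(\delta J)^e=0$ and a continuous map of $\T_Q$-algebras $\cR_Q^{[a,b]}\to\T/J$ under which
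$$\tr(g)\mapsto\sum_it_{v,i}({\rm Art}^{-1}g)\qquad(v\in Q,\ g\in W_{F_v}).$$
\end{thm}

We take $[a,b]$ large enough for both this theorem and Lemma \ref{base}. Replacing $\delta$ by $p\delta$, we assume that $\delta\in\fm$.

We also need two facts about the cotangent module $\Omega_Q=\fp/\fp^2$, where $\fp\subset\cR_Q^{[a,b]}$ is the prime defined by $r_1$. Write $\lg$ for length over $\Oo$.
\begin{enumerate}[(A)]
\item (\cite{NT} Proposition 2.15.) Let ${\rm Sel}_Q(m)\subset H^1(G_{F,S\cup Q},\ad r_1/\varpi^m)$ be the group of self-extensions of type $[a,b]$ above $p$. The trace defines a map ${\rm Sel}_Q(m)\to\Hom(\Omega_Q,\Oo/\varpi^m)$. Its kernel and cokernel are killed by a power of $p$ independent of $Q$ and $m$.
\item (\cite{AHTWb} Proposition 3.5.) There are Taylor--Wiles sets $Q'$ of a fixed size, with $q_v\equiv 1$ modulo arbitrarily high powers of $p$, such that the discriminants of the $r_1({\rm Frob}_v)$ have bounded valuation, and $\Omega_{Q'}$ has a submodule of bounded index generated by $n\#Q'-l_0$ elements.
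\end{enumerate}
Statement (B) has three hypotheses. The representation $r_1$ must be generic at $S$, which follows from purity. The group $H^1$ of the image of $(\ad r_1,\epsilon)$ with values in $\ad r_1(1)\otimes E$ must vanish, which follows from the central element $\gamma_0$. Finally $r_1(G_{F_\infty})$ must be enormous, which holds because by (i) its elements with distinct eigenvalues span $M_n(E)$.

\subsection{Proof of Theorem \ref{aut}}
For each large $N$ let $Q_N=Q_N'\sqcup Q_N''$ be a Taylor--Wiles set with $Q'_N$ as in (B) and $Q''_N$ as in Proposition \ref{newton}. By Chebotarev's theorem we can choose $Q_N''$ with $r_1(\phi_i)\equiv r_1(\sigma_i)\bmod p^N$. The size $h$ of $Q_N$ does not depend on $N$, and we identify the sets $Q_N$ by numbering them. Put
$$\Lambda_\infty=\Oo[[s_{v,j}:v\in Q_N,\ 0\le j<n]],\quad \fs=(s_{v,j}),\quad\Lambda_N=\Lambda_\infty/(p^N,s_{v,j}^N),$$
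and $f_v(X)=1+n!\sum_js_{v,j}X^j$. We take the $q_v$ close enough to $1$ for Proposition \ref{deform} to apply with $\Lambda'=\Lambda_\infty/(n!p^N,s_{v,j}^N)$.

\emph{Step 1: the Galois side.} Let $\cR'_N$ be the quotient of $\cR_{Q_N}^{[a,b]}\widehat\otimes\Lambda_\infty$ by the relations
\begin{equation}\label{rel}
\tr(\tau_v\phi_v^k)=\tr\big(f_v(\phi_v)\phi_v^k\big)\qquad(v\in Q_N,\ 0\le k<n).
\end{equation}
Let $\Omega'_N$ be its cotangent module at the point given by $r_1$ and $\fs=0$. We claim that
\begin{equation}\label{tangent}
\lg(\Omega'_N/\varpi^m)\le(nh-l_0)m+O(1)\qquad(m\le N),
\end{equation}
uniformly in $m$ and $N$.

The groups in (A) have boundedly many generators, so their lengths differ by $O(1)$. By (B), $\lg{\rm Sel}_{Q'_N}(m)\le(n\#Q_N'-l_0)m+O(1)$. Allowing ramification at a place of $Q''_N$ adds at most the length of the Frobenius invariants of $\ad r_1/\varpi^m$, which is $nm+O(1)$. This proves the bound for $\Omega_{Q_N}$. The relations \eqref{rel} place the elements $n!\sum_j\tr r_1(\phi_v^{j+k})\,ds_{v,j}$ in the image of $\Omega_{Q_N}$. The determinant of $(\tr r_1(\phi_v^{j+k}))_{j,k}$ is the discriminant of $r_1(\phi_v)$, which has bounded valuation. So $\Omega_{Q_N}\to\Omega'_N$ has bounded cokernel, and \eqref{tangent} follows.

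Choose $g$ elements of $\fm\subset\T_{Q_N}$ that topologically generate $\cR_{Q_N}$, with $g$ independent of $N$ and the first element equal to $\delta$. They define a surjection
$$P=\Lambda_\infty[[Z_1,\dots,Z_g]]\to\cR_N',$$
with kernel $\fa_N$ say. They also define a surjection $P\to\cR_\emptyset$ that kills $\fs$.

Proposition \ref{newton} gives a map $\cR'_N\to A/p^NI$: take the determinant of $\tilde r_N$, send $s_{v_i,1}$ to $b_i/n!\in pI$ for $v_i\in Q''_N$, and send the other $s_{v,j}$ to zero. Lift it to $\psi_N:P\to A$. Then $x_j\psi_N$ is the point of $\cR_\emptyset$ defined by $r_j$.

\emph{Step 2: the automorphic side.} Write $Q=Q_N$ and $G_Q=\prod_{v\in Q}\GL_n(F_v)$. Let $\mathcal F$ be the module of $U^Q$-equivariant functions $\GL_n(\mathbf A_F^{\infty,Q})\to V_\lambda\otimes\Lambda_N$. For a $\Lambda_N[G_Q]$-module $\Pi$ that is free over $\Lambda_N$, let $C(\Pi)$ be the cochain complex of the discrete group $\GL_n(F)$ with values in $\Hom_{\Lambda_N}(\Pi,\mathcal F)$. It carries an action of $\T_Q$. Its terms are products of copies of the Artinian ring $\Lambda_N$, so they are free and their formation commutes with quotients of $\Lambda_N$. For an open subgroup $U_Q'\subset U_Q$, Shapiro's lemma shows that $C(\Lambda_N[G_Q/U'_Q])$ computes $R\Gamma(X_{U^QU_Q'},V_\lambda\otimes\Lambda_N)$.

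Take $\Pi=\bigotimes_v\Pi_{f_v}$. By Proposition \ref{deform}, $C(\Pi)/\fs$ computes $R\Gamma(X_U,V_\lambda/p^N)$. So $C(\Pi)$ is homotopy equivalent to a bounded minimal complex of finite free modules. Let $C_N$ be a minimal model of its $\fm$-part, and $C_0$ one of $R\Gamma(X_U,V_\lambda)_\fm$. Then
$$C_N/\fs\cong C_0/p^N,$$
and in particular the ranks of $C_N$ do not depend on $N$. Through the chosen Hecke operators, $P$ acts on $C_N$ in the homotopy category.

We claim that $(pZ_1\fa_N)^{e'}$ acts by null-homotopic maps, for some $e'$ independent of $N$. Put $\cV=\bigotimes_v\cV_{f_v}$. The freeness in Proposition \ref{deform}(1) gives a spectral sequence
$$H^i\Big(\prod_{v\in Q}\Delta_v,\ H^j(X_{U_1(Q)},V_\lambda/p^N)_\fm\otimes\Lambda_N\Big)\Rightarrow H^{i+j}(C(\cV))_\fm,$$
formed with the twisted action. A group acts trivially on its own cohomology, so the terms on the left are modules over the quotient of $\T\otimes\Lambda_N$ by all the relations $\zeta_i=f_v(\alpha_i)$. By Theorem \ref{lgc} the equations \eqref{rel} hold in this quotient modulo $J$. Hence $(Z_1\fa_N)^e$ kills these terms.

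With $d_0=\dim X_U+1$, it follows that $(Z_1\fa_N)^{ed_0}$ kills the abutment in degrees less than $d_0$. The maps $\Pi\to\cV\to\Pi$ then show that $n!^h(Z_1\fa_N)^{ed_0}$ kills $H^*(C_N)$. A product of $d_0$ endomorphisms of $C_N$ that vanish on cohomology is null-homotopic. This proves the claim.

\emph{Step 3: patching.} Choose bases of $C_N$ and chain maps representing the $Z_i$. Consider these data together with the isomorphisms $C_N/\fs\cong C_0/p^N$, the actions of the $Z_i$ on $C_0$, the ideals $\fa_N$, the maps $\psi_N$ and the surjections $P\to\cR_\emptyset$. Modulo any fixed power of the maximal ideals there are finitely many possibilities. So all of them converge along a subsequence, and we obtain:
\begin{itemize}
\item a bounded complex $C_\infty$ of finite free $\Lambda_\infty$-modules, with an action of $P$ up to homotopy and with $C_\infty/\fs\cong C_0$;
\item an ideal $\fa\subset P$ such that $(pZ_1\fa)^{e'}$ kills the finitely generated $P$-module $H=H^*(C_\infty)$;
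\item a map $\psi:P/\fa\to A$ and a surjection $P\to\cR_\emptyset$, such that $x_j\psi$ is the point of $\cR_\emptyset$ defined by $r_j$.
\end{itemize}
Let $\fp_j\supset\fs$ be the kernel of $x_j\psi$ in $P$. Letting $N$ and then $m$ tend to infinity in \eqref{tangent} shows that $(P/\fa)_{\fp_1}$ has embedding dimension at most $nh-l_0$.

\emph{Step 4: supports.} Every system of Hecke eigenvalues in $H^*(C_0)\otimes\ov\Q_p$ has a Galois representation \cite{Sch}, and so defines a point of $\cR_\emptyset$. As $P\to\cR_\emptyset$ is onto, $H^*(C_0)_{\fp_j}$ is the generalised eigenspace belonging to $r_j$. Since $r_j$ is irreducible, Franke's theorem shows that only cuspidal representations contribute to it, and they do so in $l_0+1$ consecutive degrees (see the proof of \cite{ACC} Theorem 2.4.10). The eigenspace is non-zero for $j=1$, and it remains to prove this for $j=0$.

The completion of $\Lambda_\infty$ at $\fs$ is regular of dimension $nh$. Over it, $C_\infty$ splits according to the primes of $P$ above $\fs$. The summand at $\fp_1$ has a non-zero minimal model of length at most $l_0$. By \cite{CG} Lemma 6.2 the cohomology of such a complex has codimension at most $l_0$, so $\dim H_{\fp_1}\ge nh-l_0$.

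Since $pZ_1\notin\fp_1$, the support of $H_{\fp_1}$ lies in ${\rm Spec}\,(P/\fa)_{\fp_1}$. By the bound on the embedding dimension, this ring is regular of dimension $nh-l_0$. It is thus a domain, and the support is its whole spectrum.

Because $A$ is a domain, the kernel of $P\to A$ is a prime. It lies between $\fa$ and $\fp_1$, so it belongs to the support of $H$. It is also contained in $\fp_0$. Hence $\fp_0$ belongs to the support of $H$. The summand of $C_\infty$ at $\fp_0$ is therefore a non-zero perfect complex, and by Nakayama's lemma its reduction modulo $\fs$ is non-zero. So $H^*(C_0)_{\fp_0}\ne0$, and $r_0$ is automorphic. \qed

\section{Oddness and elements in critical Selmer groups}

\begin{proof}[Proof of Theorem \ref{odd}]
For $d=1$ every bilinear form is symmetric. For $d\geq2$, Proposition \ref{companion} and Theorem \ref{aut} give a CM extension $F/K$ and a totally odd polarized $W$ such that $R|_{G_F}\otimes W$ is irreducible and automorphic. It is polarized, so it is totally odd by Theorem \ref{bc}. Signs are multiplicative, so $R|_{G_F}$ is totally odd. Every infinite place of $K^+$ lies below one of $F^+$, and the theorem follows.
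\end{proof}

\begin{cor}\label{short}
Let $p>2$. Every polarized $(R,\Psi)$ with $R$ regular and short crystalline above $p$ is totally odd.
\end{cor}

\begin{proof}
We know that $R$ is potentially diagonalizable. Suppose that it is reducible on $G_{K_\infty}$. Then $\End_{G_{K_\infty}}(R)$ is a semisimple representation of the abelian group $\Gal(K_\infty/K)$ whose invariants are a proper subspace. So it contains a non-trivial character $\chi$, and $R\cong R\otimes\chi$. Taking determinants shows that $\chi$ has finite order. It is crystalline, as it occurs in $\ad R$, and hence unramified above $p$. This is impossible, since $p$ is unramified in $K$ and so $K_\infty/K$ is totally ramified above $p$. Thus Theorem \ref{odd} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{selmer}]
Insert the sign given by Corollary \ref{short} into Theorem \ref{berger}.
\end{proof}

In particular, for regular $R$ the hypothesis $\sign(R)=1$ can be deleted from \cite{Ber} Corollary 7.3, which produces classes for the critical twists $\As^{(-1)^{w+1}}(\rho)(2i-w)$. The hypothesis on the Selmer group can likewise be deleted from \cite{Ber} Corollary 8.3.

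\begin{example}\label{ex}
Regularity cannot be omitted from Theorem \ref{selmer}. The Hilbert class field of $\Q(\sqrt{229})$ is a totally real $S_3$-extension of $\Q$. Let $\sigma$ be its two-dimensional representation, and take $p=3$, $K=\Q(i)$, $R=\sigma|_{G_K}$, $\Psi=\det\sigma$, $\rho=1$ and $\Sigma^+=\{229\}$. The hypotheses of Theorem \ref{berger} hold, and the sign is $-1$ because $\sigma(\tilde c)=1$.

The representation $\As^{-\Psi(\tilde c)}(\rho)\otimes\Psi$ is the quadratic character of $\Q(\sqrt{-229})$. It is ramified at $229$, so the local $H^1$ there vanishes and the Selmer group consists of everywhere unramified classes. As $\Q(\sqrt{-229})$ has class number $10$, the Selmer group is trivial.
\end{example}

\section{The Fontaine--Mazur conjecture}

Over totally real fields, Theorem \ref{odd} gives the parity that the Fontaine--Mazur and Langlands conjectures predict for essentially self-dual representations.

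\begin{cor}
Let $p>2$ and let $K^+$ be totally real. Let $\sigma:G_{K^+}\to\GL_d(\ov\Q_p)$ be regular, potentially diagonalizable above $p$ and irreducible over $K^+(\mu_{p^\infty})$, with $\sigma^\vee\cong\sigma\otimes\Psi$. Then either the corresponding pairing is symplectic and $\Psi$ is totally odd, or it is orthogonal and $\Psi$ is totally even.
\end{cor}

\begin{proof}
Choose a CM quadratic extension $K/K^+$ that preserves the image of $(\sigma,\epsilon)$. Let $\varepsilon=\pm1$ be the sign of the pairing $(\cdot,\cdot)$ on $\sigma$. The form $\langle x,y\rangle=(x,\sigma(c_v)y)$ polarizes $\sigma|_{G_K}$ and has sign $\varepsilon\Psi(c_v)$ (compare \cite{Ber} Example 5.8). This sign is $+1$ by Theorem \ref{odd}.
\end{proof}

\begin{rem}\label{left}
One expects every regular de Rham polarized representation to be totally odd. Theorem \ref{odd} falls short of this in three respects, none of which affects the setting of Theorem \ref{berger}.
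\begin{enumerate}
\item Potential diagonalizability is used, only in Proposition \ref{companion}, to find a potentially automorphic representation linked to $R\otimes W$ above $p$.
\item The prime $2$ is excluded, in particular by our use of the Dwork family.
\item Irreducibility over $K(\mu_{p^\infty})$ is needed to bound the obstruction group in Proposition \ref{newton}.
\end{enumerate}
\end{rem}

\end{document}
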